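\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}^*}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{The optimal arithmetic condition for the global linearization of two commuting analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $1,\theta_1,\dots,\theta_d$ be rationally independent, $d\ge2$, and let $q_k$ be the denominators of the best simultaneous approximations of $\theta=(\theta_1,\dots,\theta_d)$. We say that $\theta$ satisfies the condition $\HH$ if there is no positive sequence $y_k$ decreasing to $0$ such that
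$$y_k-y_{k+1}\le\frac1{q_k}\log^+\frac{\log q_{k+1}}{\log(1/y_{k+1})}$$
for all large $k$. We prove that under this condition any $d$ commuting analytic diffeomorphisms of the circle with rotation numbers $\theta_1,\dots,\theta_d$ are simultaneously analytically conjugate to rotations. They are not assumed to be close to rotations. We then prove that for $d=2$ the condition is also necessary. This is the analogue for commuting pairs of Yoccoz's optimal global theorem, and it settles the analytic form of Moser's problem for pairs with independent rotation numbers.
\bigskip\par
\noindent\textbf{Subject Classification:} Primary: 37E10; Secondary: 37F50, 11J13\\
\textbf{Keywords:} circle diffeomorphisms, Brjuno function, simultaneous approximation, small divisors
\end{abstract}

\section*{Introduction}
An irrational number whose convergents have denominators $q_n$ is a \emph{Brjuno number} when the series $\sum q_n^{-1}\log q_{n+1}$ converges. Yoccoz showed that these are exactly the rotation numbers for which every holomorphic germ is linearizable \cite{Yo1}, and also those for which every analytic circle diffeomorphism close enough to a rotation is linearizable \cite{Yo2}. Without the closeness assumption the answer changes. Completing the work of Herman \cite{He}, Yoccoz found the optimal condition $\mathcal H$ for this global problem \cite{Yo2}. It is stronger than Brjuno's, and it is expressed by a nonlinear recursion instead of a series.

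Luzzi, Marmi, Nakada and Natsui \cite{LMNN} studied the generalized Brjuno functions, in which the logarithm is replaced by another function $u$ singular at the origin. The choice $u(x)=\log\log(3/x)$ leads to the series $\sum q_n^{-1}\log\log q_{n+1}$. P\'erez-Marco \cite{PM1} proved that its convergence is the optimal condition for germs with no periodic orbits near the fixed point. We shall see that a nonlinear version of this series governs commuting circle diffeomorphisms.

Moser \cite{Mo} proved that commuting diffeomorphisms close to rotations are simultaneously linearizable when their rotation numbers satisfy a simultaneous Diophantine condition. Fayad and Khanin \cite{FK} removed the closeness assumption, in the smooth and in the analytic category. For commuting germs, conditions of Brjuno type are known to suffice \cite{GY,Bi,Ra}, and Biswas \cite{Bi} showed that a doubly logarithmic condition suffices if one assumes that there are no periodic orbits. In the other direction, P\'erez-Marco constructed non-linearizable germs and circle diffeomorphisms with large centralizers for some very Liouville rotation numbers \cite{PM2,PM3}. To our knowledge, no optimal condition for commuting maps appears in the literature.

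The aim of this paper is to determine the optimal global condition for two commuting analytic circle diffeomorphisms. We prove the following: \emph{if $1,\theta_1,\theta_2$ are rationally independent, then all commuting pairs with rotation numbers $\theta_1,\theta_2$ are analytically linearizable if and only if $(\theta_1,\theta_2)$ satisfies $\HH$}. The condition is much weaker than Brjuno's. It holds for instance when $\log\log q_{k+1}=O(q_k^{1-s})$ for some $s>0$.
\bigskip\par
In \S 1 we define $\HH$ and collect some tools.

In \S 2 we prove that $\HH$ is sufficient for any number $d\ge2$ of diffeomorphisms (Theorem \ref{suff}). The main point is Lemma \ref{rigid}. If a strong resonance behaved as it does for a single map, two independent elements of the group would act on a complete cylinder, and this forces linearizability. The mechanism is the one that makes centralizers of parabolic germs rigid \cite{Ec}. It takes over the role played in \cite{PM1,Bi} by the absence of periodic orbits.

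In \S 3 we prove that $\HH$ is necessary for $d=2$ (Theorem \ref{nec}). We work from small scales to large ones, as in Yoccoz's inverse renormalization \cite{Yo1,Yo2}, with models inspired by the Riemann surfaces of P\'erez-Marco \cite{PM1,PM2}. The new difficulty is that at each step a subgroup of rank two must be extended to a much wider strip than the whole group.

\section{The condition $\HH$}
\subsection{Some basic notions}
The letters $C,c$ denote positive constants, and $\|x\|$ is the distance from $x$ to $\Z$. For $\theta\in\R^d\setminus\Q^d$ put $\omega(n)=\max_j\|n\theta_j\|$. Let $q_0=1$, let $q_{k+1}$ be the least $n>q_k$ with $\omega(n)<\omega(q_k)$, and let $\delta_k=\omega(q_k)$. If $p_{k,j}$ is the integer nearest to $q_k\theta_j$, the vector $(q_k,p_{k,1},\dots,p_{k,d})$ is primitive. The following facts are classical, see \cite{La}.

\begin{lem}\label{best}
\emph{(i)} $1/(2q_{k+1})\le\delta_k\le Cq_{k+1}^{-1/d}$.

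\emph{(ii)} $\sum_{j\ge k}q_j^{-s}\le C_sq_k^{-s}$ for all $s>0$.

\emph{(iii)} If $(q,p)$ is primitive and $\max_j|q\theta_j-p_j|<1/(2q)$, then $q$ is one of the $q_k$.
\end{lem}
\begin{proof}
If the integer vectors nearest to $n(1,\theta)$ and $q(1,\theta)$ are not proportional, a $2\times2$ minor gives $1\le n\omega(q)+q\omega(n)$. This yields (iii) and the lower bound in (i). The upper bound is Dirichlet's theorem. Among the vectors $q_i\theta-p_i$, $k\le i\le k+2^d$, two lie in the same orthant. The difference $n$ of their denominators has $\omega(n)\le\delta_k$, so $n\ge q_k$. Hence $q_{k+2^d}\ge2q_k$, and (ii) follows.
\end{proof}

Let $\Lambda=\Z+\Z\theta_1+\dots+\Z\theta_d\subset\R$ and let $S\in\Lambda$ be positive. An \emph{action normalized by $S$} is a homomorphism $\lambda\mapsto F_\lambda$ from $\Lambda$ to the increasing real-analytic diffeomorphisms of $\R$, such that $F_S(x)=x+S$ and $F_\lambda$ has translation number $\lambda$. The function
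$$\varphi_\lambda=F_\lambda-\id-\lambda$$
is then $S$-periodic and vanishes somewhere on $\R$. When $1,\theta_1,\dots,\theta_d$ are independent, actions normalized by $1$ are the same thing as commuting orientation-preserving analytic circle diffeomorphisms with these rotation numbers. An action is \emph{linearizable} if an analytic diffeomorphism of $\R$ conjugates all the $F_\lambda$ to translations.

We write $\B_y=\{|\im z|<y\}$, and call a holomorphic map \emph{real} if it commutes with complex conjugation. For $i\in\Z$ let
$$V_i=\{|\re\zeta-i|<\tfrac14\},\qquad \Sigma_i=\{-\tfrac18<\re\zeta-i<\tfrac98\}.$$

\begin{lem}\label{glue}
Let $m\ge1$ be an integer, let $3\le Y\le\infty$, and let $m\eta$ be small. Let $\gamma_i$ be real holomorphic maps on $V_i\cap\B_Y$ with $|\gamma_i-\id|\le\eta$ and $\gamma_{i+m}(\zeta+m)=\gamma_i(\zeta)+m$. Then there are real univalent maps $\Psi_i$ on $\Sigma_i\cap\B_{Y-2}$ such that $\Psi_{i+m}(\zeta+m)=\Psi_i(\zeta)+m$, $\Psi_{i-1}=\Psi_i\circ\gamma_i$ near the line $\re\zeta=i$, and
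$$|\Psi_i'-1|\le Cm\eta,\qquad|\Psi_i(\zeta)-\zeta|\le Cm\eta(1+|\im\zeta|).$$
\end{lem}
\begin{proof}
Let $\beta$ be a smooth function equal to $0$ on $(-\infty,\frac45]$ and to $1$ on $[\frac56,\infty)$. Put $h_i=\id+\beta(\re\zeta-i)(\gamma_{i+1}-\id)$. Define $\mu$ as the Beltrami coefficient of $h_i^{-1}$ on $h_i(\{\frac45\le\re\zeta-i\le\frac56\}\cap\B_{Y-1})$, and as $0$ elsewhere. It is $m$-periodic and symmetric, and $|\mu|\le C\eta$. The solution $\psi$ of the Beltrami equation fixing $0,m,\infty$ commutes with conjugation and with $\zeta+m$. The maps $\Psi_i=\psi\circ h_i$ are conformal on slightly larger domains than required, and satisfy the stated identities.

For $|t|\le\frac12$ the normalized solution $\psi_t$ for $t\mu/\sup|\mu|$ is $3$-quasiconformal, commutes with $\zeta+m$ and depends holomorphically on $t$ \cite{AB}. By quasisymmetry, $|\psi_t(\zeta)-\psi_t(\zeta')|\le Cm$ when $|\zeta-\zeta'|\le m$. The Schwarz lemma in $t$ gives $|\psi(\zeta)-\psi(\zeta')-(\zeta-\zeta')|\le Cm\eta$ for such points. Both estimates follow, the first one by Cauchy's inequality.
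\end{proof}

Suppose that $F$ is real and $\eta$-close to $\zeta+1$ on a wide rectangle or vertical strip. Taking $m=1$ and $\gamma_1=F^{-1}+1$, we obtain a real \emph{Fatou coordinate} $\Phi$, with $\Phi\circ F=\Phi+1$ and $\Phi'=1+O(\eta)$. The functional equation extends it to any bounded number of fundamental domains.

\subsection{Collapsing sequences}
For $0<y<1$ put
$$\Gamma_k(y)=\frac1{q_k}\log^+\frac{\log q_{k+1}}{\log(1/y)} .$$
A \emph{collapsing sequence} is a non-increasing sequence $(y_k)_{k\ge k_0}$ in $(0,1)$ which tends to $0$ and satisfies $y_k-y_{k+1}\le\Gamma_k(y_{k+1})$. We say that $\theta$ \emph{satisfies the condition $\HH$} if it has no collapsing sequence.

\begin{lem}\label{arith}
\emph{(i)} If $(y_k)$ is collapsing and $0<\sigma\le1$, then $y_k\ge q_k^{-\sigma}$ for all large $k$.

\emph{(ii)} If a positive non-increasing sequence $y_k\to0$ satisfies $y_k\le\sum_{j\ge k}\Gamma_j(y_{j+1})$ for all large $k$, then $\theta$ has a collapsing sequence.
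\end{lem}
\begin{proof}
(i) Write $y_k=q_k^{-\sigma_k}$, so that $y_k-y_{k+1}\le q_k^{-1}\log^+(1/\sigma_{k+1})$. Suppose that $\sigma_k\ge\sigma/2$ for all large $k$. Summing, $y_k\le C/q_k$. Then $\sigma_k\ge1-C/\log q_k$, and summing again, $y_k\le C/(q_k\log q_k)$. So $\sigma_k>1$ and $y_k$ is eventually constant, which is absurd.

Hence $\sigma_k<\sigma/2$ infinitely often. If also $\sigma_l>\sigma$ infinitely often, take such a large $l$ and the last $k<l$ with $\sigma_k<\sigma/2$. Then $y_l\ge y_k-C/q_k\ge q_k^{-\sigma}\ge q_l^{-\sigma}$, a contradiction.

(ii) Start from $\tilde y_{k_0}=y_{k_0}$ and put $\tilde y_{k+1}=\max(y_{k+1},\tilde y_k-\Gamma_k(y_{k+1}))$. This sequence is non-increasing, and it satisfies the recursive inequality because $\Gamma_k$ is increasing. If $\tilde y_k=y_k$ infinitely often, it tends to $0$. Otherwise $\tilde y_k=y_l-\sum_{l\le j<k}\Gamma_j(y_{j+1})$ for some $l$ and all $k>l$, and again it tends to $0$.
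\end{proof}

\begin{rem}
For fixed $y$, the series $\sum\Gamma_k(y)$ converges exactly when $\sum q_k^{-1}\log\log q_{k+1}$ does. When $d=1$ this is the generalized Brjuno condition of \cite{LMNN} for $u(x)=\log\log(3/x)$. If this series diverges, any $y$ can be halved in finitely many steps, so $\HH$ fails. But $\HH$ also fails as soon as $\log\log q_{k_i+1}\ge q_{k_i}/i^2$ along a subsequence: take $y_k=1/(2i)$ for $k_{i-1}<k\le k_i$.

In the other direction, if $\log\log q_{k+1}=O(q_k^{1-s})$ with $0<s<1$, a collapsing sequence would be $O(q_k^{-s})$. So $\HH$ holds by Lemma \ref{arith}. This covers every vector with one Brjuno component, even if that component does not satisfy $\mathcal H$.
\end{rem}

\section{The linearization theorem}
\begin{theo}\label{suff}
Let $d\ge2$, let $1,\theta_1,\dots,\theta_d$ be rationally independent, and assume that $\theta$ satisfies $\HH$. Then any commuting orientation-preserving analytic diffeomorphisms of the circle with rotation numbers $\theta_1,\dots,\theta_d$ are conjugate to rotations by a common analytic diffeomorphism.
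\end{theo}

\subsection{Reduction to a perturbative problem}
The \emph{size on $\B_y$} of an action normalized by $1$ is $\max_j\sup_{\B_y}|\varphi_{\theta_j}|$. It is infinite if these functions do not extend to $\B_y$. The next statement adapts the first step of Yoccoz's global theorem \cite{Yo2}.

\begin{prop}\label{entry}
Let $1,\theta_1,\dots,\theta_d$ be independent. Given an action normalized by $1$ and $A,\eta>0$, there are a basis $S,S_1,\dots,S_d$ of $\Lambda$ with $|S_j|<S$, and an analytic coordinate on $\R$, in which $F_S(x)=x+1$ and $|F_{S_j}(z)-z-S_j/S|\le\eta$ on $\B_A$.
\end{prop}
\begin{proof}
Let $F=F_{\theta_1}$, and let $P_n/Q_n$ be the convergents of $\theta_1$, with $n$ even and tending to infinity. Put $S=Q_n\theta_1-P_n$ and $S_1=Q_{n+1}\theta_1-P_{n+1}$. For $i\ge2$ choose $0\le j<2Q_{n+1}$ and $l\in\Z$ such that $S_i=\theta_i+j\theta_1-l$ has $|S_i|<S$.

We use three classical facts \cite{He,Yo3}. For any $x$, the first $Q_{n+1}$ images of $[x,F_S(x)]$ under $F$ have disjoint interiors modulo $1$. Next, $F_S-\id\to0$ uniformly. Finally, $F_S'\to1$ uniformly.

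Let $m=F_S(0)$ and $d_j=(F^j)'(0)$, where $0\le j\le2Q_{n+1}$. For fixed $R$, the interval $[-Rm,Rm]$ is covered by $O(R)$ fundamental intervals of $F_S$. So $F^j$ has distortion at most $e^{CR}$ on it. Moreover $\sum md_j\le C$ and $\max md_j\to0$. Put $z_j=F^j(m\xi)-F^j(0)$ and $w_j=md_j/z_j$. Taylor's formula gives
$$w_{j+1}=w_j-a_jmd_j+O\big((md_j)^2/|w_j|\big),\qquad w_0=1/\xi,$$
where the $a_j$ are real, bounded and independent of $\xi$. With $b_j=\sum_{i<j}a_imd_i$ we get $w_j=1/\xi-b_j+o(1)$, as long as the previous $w_i$ are bounded away from $0$.

For real $|\xi|\le R$ the distortion bound gives $|w_j|\ge e^{-CR}/R$ for all $j$. Hence $|b_j|<1/R$ for large $n$. As $R$ is arbitrary, $b_j\to0$ uniformly in $j$. By induction on $j$, we now have $w_j=1/\xi+o(1)$ for complex $|\xi|\le R$ too.

Thus for each element $\lambda$ of the basis, $F_\lambda(m\xi)=F_\lambda(0)+F'_\lambda(0)m\xi(1+o(1))$ on compact sets. Since $F_S^{-1}\le F_\lambda\le F_S$ on $\R$, the slope $F_\lambda'(0)$ tends to $1$. In the coordinate $\xi$, each $F_\lambda$ is therefore $o(1)$-close to a bounded translation on any compact set, and $F_S\to\xi+1$. It remains to pass to a Fatou coordinate of $F_S$ and to use periodicity.
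\end{proof}

In the rest of \S 2.1 and in \S 2.2, actions are normalized by $1$. The $\theta_j\in[-1,1]$ may be dependent, but $\Lambda$ has rank at least $3$. The constants depend only on $d$. The following is Moser's iteration step \cite{Mo}.

\begin{lem}\label{kam}
Let $N$ be large and $N^{-1/4}\le y\le\frac12$. Assume that the size on $\B_y$ is at most $N^{-40}$ and that $\omega(n)\ge N^{-30}$ for $1\le n\le N$. Then a change of coordinate which is $1/N$-close to the identity in $C^1(\B_y)$ makes the size at most $(2N)^{-40}$ on $\B_{y-2\sigma}$, where $\sigma=N^{-3/4}$.
\end{lem}
\begin{proof}
Write $\varphi_j=\varphi_{\theta_j}$. For $0<|n|\le N$ choose $j=j(|n|)$ with $\|n\theta_j\|=\omega(|n|)$, and put $\hat u(n)=\hat\varphi_j(n)/(1-e^{2\pi in\theta_j})$. The resulting real trigonometric polynomial satisfies $|u|,|u'|\le CN^{-8}$ on $\B_y$. Commutation gives
$$\varphi_i(z+\theta_j)-\varphi_i(z)-\varphi_j(z+\theta_i)+\varphi_j(z)=O(N^{-80}/\sigma)\quad\text{on }\B_{y-\sigma}.$$
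Comparing Fourier coefficients for $|n|\le N$, and noting that the others contribute $O(e^{-N\sigma})$, we get $\varphi_i(z)+u(z+\theta_i)-u(z)=\hat\varphi_i(0)+O(N^{-48})$ on $\B_{y-\sigma}$. So $\id+u$ conjugates $F_{\theta_i}$ to $z+\theta_i+\hat\varphi_i(0)+O(N^{-47})$ on $\B_{y-2\sigma}$. The translation number being $\theta_i$, we have $\hat\varphi_i(0)=O(N^{-47})$.
\end{proof}

\subsection{Resonances}
\begin{lem}\label{rigid}
Let $F=\id+v$ and $G=\id+u$ be two elements of an action, with translation numbers $\eps>0$ and $\eps'$, where $|\eps'|<\eps$ and $\eps'/\eps\notin\Q$. Assume that $|u|,|v|,|u'|,|v'|\le\eta$ on $\B_y$, where $\eta$ is less than a small absolute constant. If $|v|>2\eps$ on a line $\im z=h$ with $0<h<y-100\eta$, then the action is linearizable.
\end{lem}
\begin{proof}
On $\R$ we have $v>0$ and $\int_x^{F(x)}dt/v=1+O(\eta)$. Hence
\begin{equation}\label{period}
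\int_0^1\frac{dx}{v}=\frac{1+O(\eta)}{\eps}.
\end{equation}
The vector field $iv$ crosses $\R$ upwards. Consider the open set of points $z$ of the circle $\{\im z=h\}/\Z$ whose backward trajectory reaches $\R/\Z$, at a point $x(z)$. There $dx/v(x)=\re(dz/v(z))$. So the points $x(z)$ fill a set of measure at most $1/(2\eps)$ for $dx/v$. By (\ref{period}), some trajectory issued from $\R$ never reaches the height $h$. By symmetry it stays in $\B_h$ at all times.

Thus the equation $Z'=v(Z)$ has a real solution $Z(\zeta)$ which is defined on the whole imaginary axis. It extends to the strip $|\re\zeta|<50$, with values in $\B_{h+50\eta}$. We have $Z'\ne0$ and $|Z''/Z'|\le\eta$, so $Z$ is almost affine on discs of bounded radius. Put $r=u(Z)/v(Z)$. Then $|r'|\le\eta(1+|r|)$. Also $|r(0)|\le1+O(\eta)$, since $F^{-1}\le G\le F$ on $\R$.

The map $F$ lifts by $Z$ to $\tilde F=\zeta+1+O(\eta)$. Wherever $|r|\le3$, the map $G$ lifts to $\tilde G=\zeta+r+O(\eta)$, and the two lifts commute. Let $\Phi$ be a Fatou coordinate of $\tilde F$ on $|\re\zeta|<10$. Then $\Phi\circ\tilde G-\Phi=\psi\circ\Phi$, where $\psi$ is $1$-periodic and $\psi\circ\Phi=r+O(\eta)$.

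Suppose that $t_0$ is the first $t>0$ with $|r(it)|=2$. Then $|r|\le3$ for $|\re\zeta|\le10$ and $|\im\zeta|\le t_0+10$. So $\psi$ is holomorphic and bounded by $4$ on $\B_s$, with $s=\im\Phi(it_0)+5$. By periodicity it differs from its mean value by less than $1/100$ at $\Phi(0)$ and at $\Phi(it_0)$. This gives $|r(it_0)|<2$, a contradiction.

Therefore $\psi$ is entire and bounded, hence constant. The map $\Phi\circ Z^{-1}$ extends to an analytic diffeomorphism of $\R$ which conjugates $F$ and $G$ to translations, whose ratio is $\eps'/\eps$. A homeomorphism commuting with both is a translation, so the whole action is linearized.
\end{proof}

\begin{prop}\label{reson}
Let $q=q_k$ be large, with $\delta=\delta_k\le q^{-30}$, and put $E=\log(1/\delta)$. Consider a non-linearizable action of size at most $q^{-40}$ on $\B_y$, where $\frac12q^{-1/4}\le y\le\frac12$. Then an analytic change of coordinate makes the size at most $\delta^{4/3}$ on a strip $\B_{y'}$, with $\min(0.99\,y,\delta^{1/120})\le y'\le y$ and
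\begin{equation}\label{loss}
y-y'\le\frac Cq\Big(\log q+\log^+\frac{E}{\log(1/y')}\Big).
\end{equation}
Moreover, either $y'\le y/10$, or the change is $1/q$-close to the identity in $C^1(\B_{y/3})$.
\end{prop}
\begin{proof}
\emph{Step 1: an almost periodic displacement.} Put $p_j=p_{k,j}$ and $\eps_j=q\theta_j-p_j$. Choose integers with $t_0q+\sum t_jp_j=1$ and $0\le t_j<q$ for $j\ge1$. For an index with $|\eps_j|=\delta$, add $(d+1)q\operatorname{sgn}\eps_j$ to $t_j$ and adjust $t_0$. Then $T=t_0+\sum t_j\theta_j$ satisfies
$$\eps:=qT-1=\sum t_j\eps_j\in[q\delta,Cq\delta].$$
Write $F_\eps=\id+v$. The maps we shall use are words of length $O(q^2)$ in the generators. On $\B_{y-2/q}$ they are $O(q^{-36})$-close to translations in the $C^2$ norm. The coordinate $\xi=\frac1q\sum_{j=0}^{q-1}(F_{jT}-jT)$ is as close to the identity, and
$$\xi\circ F_T=\xi+(1+v)/q .$$
We pass to this coordinate and keep the same notation. Let $\eta=q^{-20}$. On $\B_{y-5/q}$ the maps $F_{\theta_j}$ and $F_T$ are $\eta$-close to translations in $C^2$, the maps $F_\eps$ and $F_{\eps_j}$ are $\eta$-close to the identity, and $|F_T(z)-z-1/q|\le|v(z)|$. By commutation, $v(F_Tz)=F_T(z+v(z))-F_T(z)=v(z)(1+O(\eta))$. Consequently
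\begin{equation}\label{almost}
|v(z+1/q)-v(z)|\le C\eta|v(z)|\quad\text{on }\B_{y-6/q}.
\end{equation}

\emph{Step 2: an upper bound for $v$.} Since $\Lambda$ has rank at least $3$, some $\eps_j/\eps$ is irrational. By Lemma \ref{rigid}, each horizontal line of $\B_{y-6/q}$ contains a point where $|v|\le2\eps$. The function
$$U(z)=\max_{0\le j<q}\log^+\frac{|v(z+j/q)|}{4\eps}$$
is subharmonic, $1/q$-periodic and at most $E$. By (\ref{almost}) it has a zero on each horizontal line.

View $U$ as a function of $w=e^{2\pi iq(z-ih)}$ on $\frac14<|w|<4$. The contraction $w\mapsto|w|$ maps its zero set in $\frac12\le|w|\le2$ onto $[\frac12,2]$. So this set has logarithmic capacity at least $3/8$ (see \cite{Rn}), and its harmonic measure in the annulus, seen from $|w|=1$, is at least an absolute constant $c_1$. Hence $\sup_{\B_h}U\le(1-c_1)\sup_{\B_{h+1/q}}U$. Iterating, we obtain
\begin{equation}\label{beurling}
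\log\frac{|v|}{4\eps}\le L(t):=C_1Ee^{-cqt}\quad\text{on }\B_{y-t},\qquad t\ge6/q .
\end{equation}

\emph{Step 3: the time coordinate.} Let $Z(x)=\bar\eps\int_0^xdt/v$, with $\bar\eps$ chosen so that $Z(1)=1$. By (\ref{period}), $\bar\eps=\eps(1+O(\eta))$. The inverse map $z(Z)$ solves $z'=v(z)/\bar\eps$. If $G$ belongs to the action, commutation shows that $\tilde G=Z\circ G\circ Z^{-1}$ satisfies
\begin{equation}\label{time}
\tilde G'(Z)=\frac{G'(z)v(z)}{G(z+v(z))-G(z)}=1+O\big(|v(z)|\sup|G''|\big).
\end{equation}
This formula extends $\tilde G$ to any strip on which $z(Z)$ is defined and takes values well inside the domains of $v$ and $G$. Put $L=L(y/2)$. Note that $L\le E/1000$.

Suppose first that $L\le1$. Then $|v|\le12\eps$ on $\B_{y-t}$ for some $t\le\min(y/2,\,Cq^{-1}\log E)$. By (\ref{almost}), $v$ is within $Cq\eta\eps$ of its average over the translations by $j/q$. This average is $1/q$-periodic, so it is constant up to $O(\eps q^{-10})$ at distance $2q^{-1}\log q$ from the boundary. Since $v$ takes the value $\eps$ on $\R$, we get $v=\eps(1+O(q^{-10}))$ there. Hence $z(Z)$ is $O(q^{-10})$-close to the identity in $C^1(\B_{y_1})$, where $y_1=y-t-3q^{-1}\log q$.

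Suppose next that $L>1$. Then $|v|/\bar\eps\le8e^L$ on $\B_{y/2}$. So $z(Z)$ extends to $\B_{y_1}$, where $y_1=ye^{-L}/40$, and takes values in $\B_{y/5}$. In this case $E>e^{cqy/2}/C_1$, which implies $y_1\ge\delta^{1/500}$.

In both cases we have $|v|\le12\eps e^L\le\delta^{0.96}$ and $|v''|\le\delta^{0.89}$ near the image of $\B_{y_1}$. By (\ref{time}), in the new coordinate $|F_{\theta_j}'-1|\le\delta^{0.9}$ and $v=\eps(1+O(\delta^{0.8}))$ on $\B_{y_1}$. We now pass to the time coordinate of this new $v$, which is $O(\delta^{0.8})$-close to the identity. Let $\sigma=\delta^{1/30}\le1/q$ and $y'=y_1-2\sigma$. By (\ref{time}) again, the size on $\B_{y'}$ becomes $O(\eps\delta^{0.9}/\sigma)$, which is less than $\delta^{4/3}$.

\emph{Step 4: the width.} If $L\le1$, then $y'\ge y/3$ and $y-y'\le C(\log q+\log E)/q$. This gives (\ref{loss}), because $\log\log(1/y')\le\log q$. It also gives $y'\ge0.99\,y$ when $E\le q$, and $y'\ge\delta^{1/120}$ when $E>q$.

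If $L>1$, then $\delta^{1/120}\le y'\le y/10$ and $\log(1/y')\le2L\log q$. So $E/\log(1/y')\ge e^{cqy/2}/(2C_1\log q)$, and the right-hand side of (\ref{loss}) exceeds $y$ for a suitable $C$.
\end{proof}

\subsection{Proof of Theorem \ref{suff}}
We consider a non-linearizable action and construct a collapsing sequence for $\theta$.

Fix a large integer $N_0$ depending only on $d$. Apply Proposition \ref{entry} with $A=N_0+1$ and $\eta=N_0^{-40}$, and divide the coordinate by $A$. We obtain an action, normalized by $1$, of a multiple $\Lambda'=t\Lambda$ of $\Lambda$. We take as generators the components of
$$\theta'=A^{-1}(1,S_1/S,\dots,S_d/S),$$
and write $\omega'$ for the function $\omega$ of $\theta'$. Call such an action \emph{$(N,y)$-normal} if the hypotheses of Lemma \ref{kam} hold. Ours is $(N_0,\frac12)$-normal, since $\omega'(n)\ge1/A$ for $n\le N_0$.

Given an $(N,y)$-normal action, apply Lemma \ref{kam}. The width decreases by less than one percent. If $\omega'(n)\ge(2N)^{-30}$ for all $n\le2N$, the result is normal with parameter $2N$. Otherwise $\theta'$ has a best denominator $r\in(N,2N]$ with $\delta=\omega'(r)<(2N)^{-30}$, and we apply Proposition \ref{reson}. The result is normal with parameter $N'=\delta^{-1/30}>2N$. Indeed the next best denominator is at least $1/(2\delta)>N'$, and the new width is at least $N'^{-1/4}$. The process therefore continues forever.

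If the widths were bounded below, all but finitely many changes of coordinate would be $1/N$-close to the identity on a fixed strip. Their composition would converge and linearize the action. So the widths tend to $0$. Starting from the parameter $N$, the steps given by Lemma \ref{kam} lose in total $O(N^{-3/4})$, which is less than half of the current width. Hence Proposition \ref{reson} is used infinitely often.

Let $r_1<r_2<\cdots$ be the denominators at which it is used, $v_j$ the widths to which it is applied, and $E_j=\log(1/\omega'(r_j))$. Then $v_j\to0$, $v_j\ge\frac12r_j^{-1/4}$, and (\ref{loss}) gives
\begin{equation}\label{vj}
v_j-v_{j+1}\le C\Big(r_j^{-3/4}+\frac1{r_j}\log^+\frac{E_j}{\log(1/v_{j+1})}\Big).
\end{equation}

We now return to $\theta$, and allow the constants to depend on $\theta'$. For large $j$, the integer vector nearest to $r_j(1,\theta')$ satisfies the relations between the generators of $\Lambda'$. As it is primitive, it defines a homomorphism from $\Lambda'$ onto $\Z$. Its values on $t,t\theta_1,\dots,t\theta_d$ form a primitive vector $(q,p)$, with $q\sim tr_j$ and $|q\theta-p|\le Ce^{-E_j}$. By Lemma \ref{best}, $q=q_{k_j}$ for some $k_j$, and $\log q_{k_j+1}\ge E_j/2$.

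For any fixed $c_2\in(0,1)$ and all large $j$, (\ref{vj}) therefore gives
$$v_j-v_{j+1}\le C_2\big(r_j^{-3/4}+\Gamma_{k_j}(c_2v_{j+1})\big),$$
where $C_2\ge1$ does not depend on $c_2$. Since $\sum_{i\ge j}r_i^{-3/4}=o(v_j)$, we deduce $v_j\le2C_2\sum_{i\ge j}\Gamma_{k_i}(c_2v_{i+1})$. Take $c_2=1/(2C_2)$ and put $y_k=c_2v_j$ for $k_{j-1}<k\le k_j$. Lemma \ref{arith}(ii) shows that $\theta$ does not satisfy $\HH$. \qed

\section{Non-linearizable pairs}
\begin{theo}\label{nec}
Let $1,\theta_1,\theta_2$ be rationally independent, and assume that $(\theta_1,\theta_2)$ does not satisfy $\HH$. Then there are two commuting analytic circle diffeomorphisms with rotation numbers $\theta_1,\theta_2$ which are not analytically linearizable.
\end{theo}

\subsection{Some definitions}
We may assume that $0<\theta_j<1$. Let $(y_k)$ be a collapsing sequence. Select the indices for which $y_k-y_{k+1}\ge2q_k^{-1/2}$, and for them put $g_k=(y_k-y_{k+1})/200$. By Lemmas \ref{best} and \ref{arith}, the other indices $j\ge k$ contribute at most $Cq_k^{-1/2}\le y_k/2$ to $y_k$. So the sum $W$ of the $g_j$ over the selected $j>k$ is at least $y_{k+1}/400$. For selected $k$ we also have
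$$e^{200q_kg_k}\log(1/y_{k+1})\le\log q_{k+1}\le C\log(1/\delta_k).$$
We keep only the selected indices beyond a large one, and \emph{renumber them} $1,2,\dots$. With $E_k=\log(1/\delta_k)$ and $W_k=\sum_{j>k}g_j<1$, we get
\begin{equation}\label{data}
100\,q_kg_k\ge\sqrt{q_k},\qquad e^{100q_kg_k}\log(3/W_k)\le E_k,\qquad q_{k+1}\ge1/(2\delta_k).
\end{equation}
In particular $E_k\ge e^{\sqrt{q_k}}$. All the estimates below hold when $q_1$ is large enough.

For $\lambda=n_0+n_1\theta_1+n_2\theta_2\in\Lambda$ let
$$\ell(\lambda)=|n_0|+|n_1|+|n_2|,\qquad\chi_k(\lambda)=n_0q_k+n_1p_{k,1}+n_2p_{k,2},\qquad H_k=\ker\chi_k .$$
The homomorphism $\chi_k$ maps $\Lambda$ onto $\Z$, and
\begin{equation}\label{chi}
|q_k\lambda-\chi_k(\lambda)|\le\ell(\lambda)\delta_k,\qquad|\chi_k(\lambda)|\le q_k\ell(\lambda).
\end{equation}
Put also $q_0=1$, $H_0=\Z$ and $S_0=1$. For $k\ge1$ the group $H_{k-1}\cap H_k$ is cyclic. It has a generator $K_k$ with $\ell(K_k)\le6q_{k-1}q_k\le q_k^2$, and $K_1=0$. We choose $S_k\in H_k\setminus H_{k+1}$ as follows.
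\begin{itemize}
\item[(I)] If $K_k\notin H_{k+1}$, then $S_k=\pm K_k$.
\item[(II)] If $K_k\in H_{k+1}$, then $S_k=\pm(q_k\theta_j-p_{k,j})$ for a suitable $j$.
\end{itemize}
The sign is chosen so that $\chi_{k+1}(S_k)>0$. Then $\ell(S_k)\le q_k^2$ and $0<S_k\le q_k\delta_k$.

Let $D_k=\exp(\sqrt{q_{k+1}}/3)$. An action is \emph{$k$-adapted} if it is normalized by $S_k$ and if, whenever $\ell(\lambda)\le q_k^{10}$, the function $\varphi_\lambda$ is holomorphic and bounded by $\delta_{k+1}^{1/2}$
\begin{itemize}
\item on $\B_{W_k}$ in all cases,
\item on $\B_{D_k}$ when $\lambda\in H_k$.
\end{itemize}
The action by translations is $k$-adapted for every $k$.

\subsection{The surgery}
\begin{prop}\label{surgery}
Every $k$-adapted action, $k\ge1$, is analytically conjugate to a $(k-1)$-adapted action.
\end{prop}
We shall also need the explicit form of the conjugacy, which is given in the proof.

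\begin{proof}
We drop the index from $q_k,\delta_k,E_k,g_k,W_k,\chi_k$. Put $S=S_{k-1}$, $m=\chi(S)$ and $\tau=S/m$. Then $\ell(S)\le q$, $m\le q^2$ and $|q\tau-1|\le q\delta$. Put also
$$Y_0=q(W+g)+10,\quad Y=2qD_{k-1},\quad L=Ee^{-0.8\sqrt q},\quad R=Ee^{2\pi Y},\quad\kappa=1/D_k .$$
By (\ref{data}), $R\le\delta^{-1/100}\le(2q_{k+1})^{1/100}$. It follows that
\begin{equation}\label{kappa}
\kappa\le e^{-5R},\qquad\kappa\le\delta^{100},\qquad\delta_{k+1}^{1/2}\le\kappa^{100}.
\end{equation}

\emph{Step 1: the model.} We call the index $k$ \emph{mild} if $g\le W$, and \emph{steep} otherwise. With $a=q^{-2/3}$, put
$$b=e^{-2\pi q(W-a)}\ \text{ if $k$ is mild},\qquad b=2\log(3/W)\ \text{ if $k$ is steep}.$$
In both cases $be^{2\pi Y_0}\le e^{20qg}\log(3/W)\le L$. Let $n=\lceil2L\rceil$ in case (I) and $n=\lceil2R\rceil$ in case (II). Define
$$X(\zeta)=c_0\Big(1+\frac bn\cos2\pi\zeta\Big)^n,\qquad Z(\zeta)=\int_0^\zeta\frac{d\zeta}{X},$$
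where $c_0$ is such that $Z(\zeta+1)=Z(\zeta)+1$. Since $c_0\ge\int_0^1e^{-b\cos2\pi x}dx$, we have $\max(1,e^{b/2}/3)\le c_0\le e^{2b}$. Moreover
\begin{equation}\label{logX}
|\log X|\le4be^{2\pi s}\ \text{ on }\B_s,\quad\text{provided that }be^{2\pi s}\le n/2 .
\end{equation}
This gives the following bounds.
\begin{itemize}
\item On $\B_{Y_0}$ we have $|X|^{\pm1}\le\delta^{-1/100}$ and $|\im Z|<D_k$.
\item In case (II), on $\B_Y$ we have $|X|^{\pm1}\le e^{4R}$ and $|\im Z|<e^{5R}\le D_k$.
\item In case (I), $X$ may vanish in $\B_Y$. But there $\log|X|\le2b+n(2\pi Y+1)$, so that $|X|\le\delta^{-1/100}$.
\end{itemize}
On $V_i$ we have $\re\cos2\pi\zeta\ge0$, so $|X|\ge c_0$ and $Z$ is defined on all of $V_i$. On the imaginary axis, $X(it)\ge c_0(1+b\cosh2\pi t)$. Integrating vertically and then horizontally, we get $|\im Z|\le c_0^{-1}(1+\frac1{2\pi}\log^+\frac1b)$ on $V_i$. By the choice of $b$,
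\begin{equation}\label{cut}
\tau Z(V_i)\subset\B_W .
\end{equation}
We denote by $\Phi^t$ the complex-time flow of $X\partial_\zeta$. On $\R$ it satisfies $Z\circ\Phi^t=Z+t$ for real $t$.

\emph{Step 2: a section of $\chi$.} Write $\chi(H_{k-1})=m_0\Z$, so that $m_0$ divides $m$. By B\'ezout's identity there is $T\in\Lambda$ with $\chi(T)=1$ and $\ell(T)\le5q$. The group $H_{k-1}$ is generated by three elements of length $O(q_{k-1}^2)$, so there is likewise $U\in H_{k-1}$ with $\chi(U)=m_0$ and $\ell(U)\le q^3$. For $i=i_0+i_1m_0+i_2m$, with $0\le i_0<m_0$ and $0\le i_1<m/m_0$, put $\lambda_i=i_0T+i_1U+i_2S$. Then
$$\chi(\lambda_i)=i,\qquad\lambda_{i+m}=\lambda_i+S,\qquad\ell(\lambda_i-\lambda_j)\le q^6+q|i-j| ,$$
and $\lambda_i-\lambda_j\in H_{k-1}$ whenever $m_0$ divides $i-j$. Put $Z_i=\tau Z-\lambda_i$. Note that $Z_{i+m}(\zeta+m)=Z_i(\zeta)$.

\emph{Step 3: gluing.} Let $\nu=\lambda_{i-1}-\lambda_i$, and define on $V_i\cap\B_{Y-1}$
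$$\gamma_i(\zeta)=\Phi^{t}(\zeta),\qquad t=\varphi_\nu(Z_{i-1}(\zeta))/\tau .$$
This makes sense by (\ref{cut}), and $|\gamma_i-\id|\le\kappa^{50}$ by (\ref{kappa}). On the real line, $Z_i\circ\gamma_i=F_\nu\circ Z_{i-1}$. Lemma \ref{glue} provides maps $\Psi_i$ on $\Sigma_i\cap\B_{Y-3}$ which are $\kappa^{40}$-close to the identity in $C^1$. The formulas
$$\Theta=F_{\lambda_i}\circ Z_i\circ\Psi_i^{-1}\quad\text{near }\Psi_i([i,i+1])$$
agree on the overlaps. They define an analytic diffeomorphism of $\R$ with $\Theta(\xi+m)=F_S(\Theta(\xi))$. Put $\hat F_\lambda=\Theta^{-1}\circ F_\lambda\circ\Theta$. The new action is $z\mapsto\tau\hat F_\lambda(z/\tau)$, and it is normalized by $S$.

\emph{Step 4: extension.} Let $\ell(\lambda)\le q^2$; this includes all $\lambda$ with $\ell(\lambda)\le q_{k-1}^{10}$. Given $i$, put $j=i+\chi(\lambda)$ and $\mu=\lambda+\lambda_i-\lambda_j$. Then $\mu\in H_k$ and $\ell(\mu)\le q^{10}$. For real $\zeta$ near $[i,i+1]$, solving $Z_j(\zeta')=F_\mu(Z_i(\zeta))$ gives
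\begin{equation}\label{formula}
\hat F_\lambda(\Psi_i(\zeta))=\Psi_j\big(\Phi^t(\zeta)+\chi(\lambda)\big),\qquad t=\sigma(\lambda)+\frac{\varphi_\mu(Z_i(\zeta))}\tau ,
\end{equation}
where $\sigma(\lambda)=\lambda/\tau-\chi(\lambda)$. By (\ref{chi}), $\sigma(\lambda)=O(q^4\delta)$.

Suppose that for all $i$ the function $t$ is holomorphic on $\Sigma_i\cap\B_s$, with $|t|\sup_{\B_s}|X|\le\delta^{0.9}$, for some $s\le Y$. Then (\ref{formula}) extends $\hat F_\lambda$ to a family of rectangles covering $\B_{s-5}$. These extensions agree, because the overlaps are connected and meet $\R$. They are $\delta^{1/2}$-close to the translation by $\lambda/\tau$.

By Step 1, this applies to every such $\lambda$ with $s=Y_0$. Since $\tau(Y_0-5)\ge W+g=W_{k-1}$, we obtain the first requirement.

Now let $\lambda\in H_{k-1}$, so that $\mu\in H_{k-1}\cap H_k=\Z K_k$. We claim that we can take $s=Y$. In case (I), $F_\mu$ is a translation. So $t=\sigma(\lambda)$ is constant, and $|X|\le\delta^{-1/100}$ on $\B_Y$. In case (II), $t$ is holomorphic on $\Sigma_i\cap\B_Y$ by Step 1. Moreover
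$$m\tau\sigma(\lambda)=m\lambda-\chi(\lambda)S\in\Z K_k\subset H_{k+1}.$$
By (\ref{chi}) for the index $k+1$, this number is $O(q^4\delta_{k+1})$. Hence $|t|\le\kappa^{50}$, while $|X|\le1/\kappa$. This proves the claim. Since $\tau(Y-5)\ge D_{k-1}$, the new action is $(k-1)$-adapted.
\end{proof}

\subsection{Proof of Theorem \ref{nec}}
For each $N$, start from the action by translations and apply Proposition \ref{surgery} with $k=N,N-1,\dots,1$. For fixed $k$, the model and all the bounds are independent of $N$. By Montel's theorem and a diagonal extraction, the actions and the maps $\Psi_i$ converge for every $k$.

We obtain $k$-adapted actions $F^k$, $k\ge0$, and analytic diffeomorphisms $\Theta_k$ with $\Theta_k\circ F^{k-1}_\lambda=F^k_\lambda\circ\Theta_k$. Formula (\ref{formula}) still holds. In the notation of the $k$-th surgery,
\begin{equation}\label{theta}
\Theta_k(z)=\tau Z\big(\Psi_0^{-1}(z/\tau)\big)\quad\text{near }[0,\tau].
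\end{equation}
The action $F^0$ is normalized by $1$, so it defines two commuting analytic circle diffeomorphisms with rotation numbers $\theta_1,\theta_2$. Suppose that it is linearized by an analytic diffeomorphism $\phi_0$, with $\phi_0\circ F^0_\lambda=\phi_0+\lambda$. Then $\phi_k=\phi_{k-1}\circ\Theta_k^{-1}$ linearizes $F^k$. The derivative $\phi_k'$ is $S_k$-periodic and has mean value $1$.

\emph{There are finitely many steep indices.} On $\R$, the function $1/X$ is largest at $\frac12$. Since $S_k\le q\delta$, there is $\zeta$ within $\delta^{0.9}$ of $\frac12$ such that $\phi_k'$ is maximal at $\tau Z(\zeta)$. As $|X'/X|\le4\pi b\le4\pi E$ on $\R$, (\ref{theta}) gives
$$\max\phi_{k-1}'\ge(1-1/q_k)\,\max_\R(1/X)\,\max\phi_k' .$$
The mean value of $1/X$ is $1$, so its maximum is at least $1$. If $k$ is steep, then $1/X\le W_k$ on half of the circle, so the maximum is at least $3/2$. Since $\max\phi_k'\ge1$ and $\max\phi_0'$ is finite, all the indices $k\ge k_0$ are mild, for some $k_0$.

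\emph{Propagation of the linearization domain.} There are $s_{k_0-1}>0$ and $A$ such that $\phi_{k_0-1}$ extends to $\B_{s_{k_0-1}}$ with $|\log\phi'_{k_0-1}|\le A$. Let $k\ge k_0$ and $a_k=q_k^{-2/3}$. By (\ref{logX}) and (\ref{theta}), $\Theta_k'=1+O(q_k^{-2})$ on the rectangle $0\le\re z\le\tau$, $|\im z|<W_k-3a_k$. Its image is wider than the period $S_k$. By induction, $\phi_k$ extends to $\B_{s_k}$ with $|\log\phi_k'|\le A+1$, where
$$s_k=(1-1/q_k)\min(s_{k-1},W_k-3a_k).$$
Put $e_k=W_k-s_k>0$. Then $e_l\le\max(e_{l-1}-g_l,0)+4a_l$. As $W_k\to0$ and $\prod(1-1/q_k)>0$, the minimum above equals $W_k-3a_k$ for infinitely many $k$. For such a $k$ we have $e_k\le4a_k$.

If $e_{l-1}\ge g_l/2$ held for all $l>k$, we would get $e_l\le e_{l-1}-g_l/4$. This would force $W_k\le16a_k$, which is false because $W_k\ge g_k\ge q_k^{-1/2}/100$. So there are arbitrarily large $l$ with $e_{l-1}<g_l/2$, that is,
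$$s_{l-1}>W_l+g_l/2 .$$

\emph{The contradiction.} Take such an $l$ and use the notation of the $l$-th surgery. Let $\lambda=q\theta_j-p_{l,j}$, with $j$ chosen so that $|\lambda|=\delta$. Let $\zeta=iq(W+g/4)$ and $z=\tau\Psi_0(\zeta)$. Then $X(\zeta)\ge b\cosh(2\pi\im\zeta)\ge e^{qg}$. In (\ref{formula}) we have $\chi(\lambda)=0$ and $t=(1+o(1))\lambda/\tau$, and $\Phi^t(\zeta)-\zeta=(1+o(1))tX(\zeta)$. Hence
$$\tfrac12\delta e^{qg}\le|F^{l-1}_\lambda(z)-z|\le\delta^{1/2}.$$
On the other hand, $\phi_{l-1}(F_\lambda^{l-1}(z))-\phi_{l-1}(z)=\lambda$ by analytic continuation. The point $z$ lies at distance at least $g/5$ from the boundary of $\B_{s_{l-1}}$, so $\phi_{l-1}'$ is almost constant between $z$ and $F_\lambda^{l-1}(z)$. Therefore $|F^{l-1}_\lambda(z)-z|\le2e^{A+1}\delta$. This is impossible for large $l$, since $qg\to\infty$.

Thus $F^0$ is not linearizable. Neither generator is linearizable on its own either, because a circle homeomorphism commuting with an irrational rotation is a rotation. \qed

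\begin{rem}
The construction uses $d=2$ through the fact that $H_{k-1}\cap H_k$ is cyclic. This allows us to make that group act by translations in case (I). We do not claim that $\HH$ is necessary when $d\ge3$.
\end{rem}

\begin{thebibliography}{LMNN}
\bibitem[AB]{AB} L. Ahlfors, L. Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960), 385--404.
\bibitem[Bi]{Bi} K. Biswas, Simultaneous linearization of germs of commuting holomorphic diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 32 (2012); arXiv:0911.2766.
\bibitem[Ec]{Ec} J. \'Ecalle, Th\'eorie it\'erative: introduction \`a la th\'eorie des invariants holomorphes, \emph{J. Math. Pures Appl.} 54 (1975), 183--258.
\bibitem[FK]{FK} B. Fayad, K. Khanin, Smooth linearization of commuting circle diffeomorphisms, \emph{Ann. of Math.} 170 (2009), 961--980.
\bibitem[GY]{GY} T. Gramchev, M. Yoshino, Rapidly convergent iteration method for simultaneous normal forms of commuting maps, \emph{Math. Z.} 231 (1999), 745--770.
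\bibitem[He]{He} M. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.
\bibitem[La]{La} J. C. Lagarias, Best simultaneous Diophantine approximations I, \emph{Trans. Amer. Math. Soc.} 272 (1982), 545--554.
\bibitem[LMNN]{LMNN} L. Luzzi, S. Marmi, H. Nakada, R. Natsui, Generalized Brjuno functions associated to $\alpha$-continued fractions, \emph{J. Approx. Theory} 162 (2010), 24--41; arXiv:0705.1690.
\bibitem[Mo]{Mo} J. Moser, On commuting circle mappings and simultaneous Diophantine approximations, \emph{Math. Z.} 205 (1990), 105--121.
\bibitem[PM1]{PM1} R. P\'erez-Marco, Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V. I. Arnold, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 565--644.
\bibitem[PM2]{PM2} R. P\'erez-Marco, Nonlinearizable holomorphic dynamics having an uncountable number of symmetries, \emph{Invent. Math.} 119 (1995), 67--127.
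\bibitem[PM3]{PM3} R. P\'erez-Marco, Fixed points and circle maps, \emph{Acta Math.} 179 (1997), 243--294.
\bibitem[Ra]{Ra} J. Raissy, Holomorphic linearization of commuting germs of holomorphic maps, \emph{J. Geom. Anal.} 23 (2013); arXiv:1005.3434.
\bibitem[Rn]{Rn} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.
\bibitem[Yo1]{Yo1} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, \emph{Ast\'erisque} 231 (1995), 3--88.
\bibitem[Yo2]{Yo2} J.-C. Yoccoz, Analytic linearization of circle diffeomorphisms, in \emph{Dynamical systems and small divisors}, Lecture Notes in Math. 1784, Springer, 2002, 125--173.
\bibitem[Yo3]{Yo3} J.-C. Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne, \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 333--359.
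\end{thebibliography}
\end{document}
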